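# INFINITE ORDER TRANSITION OF 2D LAYERED RANDOM ISING MODELS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

The square lattice Ising model is studied with bounded random couplings which are constant along each row and independent from row to row. The disorder has any finite strength and may produce frustration. For every non-degenerate distribution, including two-valued ones, the free energy is proved to be infinitely differentiable at all positive temperatures. For every distribution with a density it is proved to be non-analytic at the critical temperature, and the exact large order form of its Taylor coefficients is obtained. They grow as $(n-1)!$ times an explicit geometric and oscillating factor, faster than at any other temperature. This establishes, on the lattice and with no weak disorder approximation, the essential singularity predicted by McCoy and Wu.

PACS NUMBERS: 05.50.+q, 02.50.-r

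---

Short range Ising systems with quenched disorder are rarely under full analytic control. Layered disorder in $d=2$ is the most favourable case, because the free energy is an integral of Lyapunov exponents of $2\times2$ matrices. These exponents, however, are explicit only for special distributions. In this paper I determine the order of the transition for independent layers without needing them in closed form. The results are the smoothness bound (13), the off-critical estimate (18) and the asymptotic formula (33).

Two models are treated together. In the first, the vertical couplings equal $J>0$ and the horizontal couplings of row $i$ equal $J_i$, a bounded random variable of either sign. In the second, the horizontal couplings equal $J>0$ and the vertical couplings between rows $i$ and $i+1$ equal $J_i$, which lies in a compact subset of $(0,\infty)$. In both, the $J_i$ are independent, identically distributed and not constant.

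M. Serva [1] solved the first model when $J_i$ takes the values $J$ and $J-K$, in the limit $K\to\infty$, and found no transition for independent rows. His solution rests on frozen rows which cut the matrix product into pieces, and these are absent at finite $K$. R. Shankar and G. Murthy [2] had mapped the first model onto random field chains and argued that its singularities are infinitely differentiable. The second model is that of B.M. McCoy and T.T. Wu [3], who predicted a smooth but non-analytic free energy from a weak disorder approximation. Special distributions were solved by Th.M. Nieuwenhuizen and H. Orland [4].

On the rigorous side, F. Comets, G. Giacomin and R.L. Greenblatt [5] proved the prediction of [3] for the continuum approximation, and stressed that this gives no result for the lattice model. The lattice problem is described as open in [6]. Sharp results on the Lyapunov exponent are available exactly at the critical temperature [6,7,8], but they do not control its temperature dependence. I borrow from [6,7] the operator $U$ below, in adjoint form, and the idea of matching two half line problems, which is due to B. Derrida and H.J. Hilhorst [9]. The main new step is to carry out the matching at complex temperature, as far as the first poles, with no regularity assumption on the density.

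Both models have a hamiltonian of the form

$$
H=-\sum_{ij}\left(J^v_i\sigma_{i,j}\sigma_{i+1,j}+J^h_i\sigma_{i,j}\sigma_{i,j+1}\right).\tag{1}
$$

Let $F(\beta)$ be $-\beta$ times the free energy per spin, let $E$ be the disorder average, and put $x^*=-\frac12\log\tanh x$. My starting point is the known transfer matrix formula [1,2,3,10]

$$
F=\frac12E\log(2\sinh2\beta J^v_i)+\frac1{2\pi}\int_0^\pi\gamma(q,\beta)\,dq,\tag{2}
$$

where $\gamma$ is the top Lyapunov exponent of the matrices

$$
T_i=\exp\{-2a_i\tau_3\}\exp\{2b(\tau_3\cos q+\tau_1\sin q)\}\tag{3}
$$

and $\tau_1,\tau_3$ are Pauli matrices. In the first model $a_i=\beta J_i$ and $b=(\beta J)^*$. In the second $a_i=(\beta J_i)^*$ and $b=\beta J$, after conjugation by the reflection which exchanges the axes of the two exponentials.

Conjugation by $\tau_1$ shows that $q\to\pi-q$ is equivalent to $a_i\to-a_i$, so one may assume $EJ_i\ge0$. The critical point $\beta_c$ is defined by

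$$
Ea_i=b.\tag{4}
$$

The $\beta$ derivative of $Ea_i-b$ never vanishes, and (4) has exactly one solution unless $EJ_i=0$, when it has none. In the first model it reads $\sinh(2\beta_cJ)\sinh(2\beta_c|EJ_i|)=1$.

It is useful to turn the matrix product into a walk between two walls. Put

$$
c_\pm=\cosh2b\pm\sinh2b\cos q,\qquad s=\sinh2b\sin q,\qquad e^D=1+s^{-2},
$$

and describe a positive vector $(v_1,v_2)$ by $e^x=c_-v_2/(sv_1)$. Since $c_+c_-=1+s^2$, the matrices act as

$$
x_i=g(x_{i-1})+z_i,\qquad g(x)=\log\frac{1+e^x}{1+e^{x-D}},\qquad z_i=4a_i-\log\frac{c_+}{c_-}.\tag{5}
$$

The function $g$ maps $\mathbb R$ onto $(0,D)$, and $g(D-x)=D-g(x)$. The growth of $v_1$ gives

$$
\gamma=-2Ea_i+\log c_++\mathcal L,\qquad \mathcal L=\lim_{i\to\infty}E\varphi(x_i),\qquad\varphi(x)=\log(1+e^{x-D}).\tag{6}
$$

By a theorem of Ruelle [11], the exponent of a compact family of matrices with strictly positive entries is real analytic in any parameter on which they depend analytically. Hence only the ends of the $q$ integral can be singular. Fix $\beta_0>0$, write $\beta=\beta_0+t$, and use $D$ as the variable near each end. For any large $D_0$ and small $t$,

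$$
F=\text{analytic}+I_++I_-,\qquad I_\pm=\frac1{2\pi}\int_{D_0}^\infty e^{-D/2}\,\nu\,\mathcal L\,dD,\tag{7}
$$

where in $I_\pm$ the increments are

$$
z=\xi+\varepsilon,\qquad \xi=4(\pm a-b).\tag{8}
$$

The functions $\nu$ and $\varepsilon$ are not random. They are holomorphic in a disc $|t|<t_0$, where $\nu=1/(2\sinh2b)+O(e^{-D})$ and $\varepsilon=O(e^{-D})$. The drift $E\xi$ vanishes only for $I_+$ at $\beta_c$.

Below, $C$ and $c$ are positive constants independent of $D$, $t$ and all integer indices. I freely decrease $t_0$ and increase $D_0$, which changes $I_\pm$ only by analytic functions.

In the strip $|\mathrm{Im}\,x|\le\pi/2$ one has $\mathrm{Re}\,e^{\pm x}\ge0$, so that

$$
g'(x)=\frac{1-e^{-D}}{(1+e^{-x})(1+e^{x-D})},\qquad \psi(x)\equiv\varphi'(x)=\frac1{1+e^{D-x}}\tag{9}
$$

satisfy $|g'|\le1-e^{-D}$ and $|\psi|\le1$. In particular $|\mathrm{Im}\,g(x)|\le|\mathrm{Im}\,x|$. Define

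$$
Uw(x)=g'(x)\,Ew(g(x)+z),\qquad \ell w=E\int_0^{g(0)+z}w(x)\,dx.\tag{10}
$$

The derivative of $E\varphi(x_m)$ with respect to $x_0$ is $U^m\psi(x_0)$. Starting from $x_0=0$ and telescoping, one finds the convergent series

$$
\mathcal L=\varphi(0)+\sum_{m\ge0}\ell U^m\psi.\tag{11}
$$

Choose $\Lambda$ so that $|\mathrm{Im}\,\xi|+|\mathrm{Im}\,\varepsilon|\le\Lambda|\mathrm{Im}\,t|$ for all couplings in the convex hull of the support, and put

$$
\Omega_m=\{|t|<t_0,\ |\mathrm{Im}\,t|<1/(2\Lambda m)\}.
$$

For $t\in\Omega_m$, a sequence of $m$ steps increases $|\mathrm{Im}\,x|$ by less than $1/2$. Therefore $\ell U^m\psi$ is holomorphic and bounded by $C$ in $\Omega_{m+1}$.

Smoothness follows from a simple observation: whenever the walls push the walk, they also contract it. Indeed, for real $x$,

$$
|g(x)-x|=|\log(1+e^{-x})-\log(1+e^{x-D})|\le-\log g'(x).
$$

Summing along a trajectory at real $t$ gives

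$$
\prod_{j=1}^mg'(x_j)\le\exp\{-|g(x_m)-g(x_0)-z_1-\dots-z_m|\}.\tag{12}
$$

The sup norm of $U^{m+1}$ on the real line is thus at most $P(|z_1+\dots+z_m|\le2D)+e^{-D}$. The increments are bounded and their variance is bounded below. By the Berry–Esseen inequality this norm is less than $1/2$ for $m=\lceil CD^2\rceil$, whatever the drift. Hence $|\ell U^m\psi|\le Ce^{-cm/D^2}$ for real $t$.

Apply the two constants theorem to the upper and lower halves of a disc in $\Omega_{m+1}$ centred on the real axis. It extends the last bound, with a smaller $c$, to discs of radius $c/(m+1)$ around the real points $|t|\le t_0/2$. Cauchy's inequality then gives

$$
|\partial_t^n(\nu\mathcal L)|\le C^{n+1}n!\sum_{m\ge0}(m+1)^ne^{-cm/D^2}\le C^{n+1}(n!)^2D^{2n+2}.
$$

This is integrable against $e^{-D/2}$. *For every non-degenerate bounded distribution, $F$ is therefore infinitely differentiable on $(0,\infty)$, and on each compact interval*

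$$
|F^{(n)}(\beta)|\le C^{n+1}(n!)^4.\tag{13}
$$

The same estimate allows one to compute Taylor coefficients under the integral in (7).

From now on assume that $J_i$ has a density. What limits the analytic continuation of (11) is the imaginary part which accumulates along a trajectory. A Gaussian convolution would absorb it, since it turns functions on $\mathbb R$ into entire functions. I therefore split each step into a smoothed step and a small remainder. Let $S$ be convolution on $\mathbb R$ with the centred Gaussian density $k$ of variance $\lambda^2$, and put $B=U(1-S)$.

To see that $B$ is small, let $\rho$ be the density of $\xi$ at $t=0$, and write $\xi(t)=Z_t(\xi(0))$. This defines $Z_t$ on an interval, because $\xi(0)$ has non-zero derivative in the coupling. Continue $Z_t$ to $\mathbb R$ with slope one. Then $Z_t(v)-v$ and its derivative are $O(|t|)$, uniformly in $v$. Moving the contour of the convolution onto a translate of the curve $Z_t(\mathbb R)$ gives

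$$
\begin{aligned}
Bw(x)&=g'(x)\int w\big(g(x)+\varepsilon+Z_t(v)\big)\rho_t(v)\,dv,\\
\rho_t(v)&=\rho(v)-Z_t'(v)\,Ek\big(Z_t(v)-\xi(t)\big).
\end{aligned}\tag{14}
$$

This holds for $w$ holomorphic, with at most exponential growth, in a strip containing both contours. Now $\rho_0=\rho-k*\rho$ tends to zero in $L^1(e^{|v|}dv)$ as $\lambda\to0$. Given $\eta\in(0,1/2)$, one can thus fix $\lambda$, and then $t_0$ by dominated convergence, so that

$$
3\int e^{|Z_t(v)|}|\rho_t(v)|\,dv\le\eta .
$$

The constants $C$ may depend on $\eta$, but $\Lambda$ does not.

I also need three simpler versions of these operators. The superscript $L$ means that $(g,z)$ is replaced by $(\log(1+e^x),\xi)$, the superscript $R$ that it is replaced by $(\log(1+e^x),-\xi)$, and the superscript $0$ that it is replaced by $(x,\xi)$. They describe the left wall, the right wall in the coordinate $y=D-x$, and the free walk.

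In each version let $d(x)$ be the point nearest to $\mathrm{Re}\,x$ in the closed range of the real map, that is in $[0,D]$, $[0,\infty)$ or $\mathbb R$. For a single wall $d(x)=x_+\equiv\max(\mathrm{Re}\,x,0)$. In all cases $|\mathrm{Re}\,g(x)-d(x)|\le\log2$ for $|\mathrm{Im}\,x|\le\pi/2$.

Measure functions by $\sup|w|e^{-\theta d}$ with $|\theta|\le1$, which I call the norm with weight $e^{\theta d}$. Then $B$ has norm at most $\eta$ and $U$ has norm at most $C$, at the cost of $\Lambda|\mathrm{Im}\,t|$ in the half width of the strip. The operator $S$ maps functions on $\mathbb R$ boundedly to functions on the full strip. Set

$$
G_N=\sum_{m=0}^{N-1}B^m,\qquad Q_N=G_NUS.\tag{15}
$$

The term $B^mUS$ is holomorphic in $t\in\Omega_{m+1}$ and maps functions on $\mathbb R$ to functions on $|\mathrm{Im}\,x|<1$ with norm at most $C\eta^m$. Consequently $Q_N(t)\to Q_\infty(0)$ in norm as $N\to\infty$ and $t\to0$ within $\Omega_N$, uniformly in $D$ and $\theta$. Unless the real line is specified, all functions below are holomorphic in $\Sigma=\{|\mathrm{Im}\,x|<1/2\}$ and norms are taken there.

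For real $t$ one has $1-Q_\infty=(1-B)^{-1}(1-U)$. So (11) is the case $N=\infty$ of

$$
\mathcal L_N=\varphi(0)+\ell\,(1-Q_N)^{-1}G_N\psi,\tag{16}
$$

and $\mathcal L_N\to\mathcal L$ at real $t$.

The truncation will be removed by the following estimate. Suppose that the $N$th term of a series is holomorphic and bounded by $\eta^{N/2}$ in discs of radius $c/(N+1)$ around the real points near $0$, and in the disc of radius $1/(8\Lambda(N+1))$ around $0$. The series can then be differentiated term by term, and its $n$th Taylor coefficient at $0$ is at most

$$
\sum_N\eta^{N/2}\big(8\Lambda(N+1)\big)^n\le C\,n!\left(\frac{32\Lambda}{|\log\eta|}\right)^n.\tag{17}
$$

Consider first a non-zero drift at $t=0$. Choose $|\theta|\le1/4$ such that $Ee^{\theta z}\le1-c$ there, for all $D\ge D_0$. By (12), on the real line,

$$
U^{m+1}e^{\theta d}\le C(Ee^{\theta z})^me^{\theta d}.
$$

Hence $(1-U)^{-1}$ and $(1-Q_\infty(0))^{-1}$ are bounded for the weight $e^{\theta d}$, uniformly in $D$. The identity $(1-Q)^{-1}=1+Q(1-Q)^{-1}$ carries the bound to $\Sigma$. By norm convergence it also holds for $Q_N(t)$ when $N\ge N_0$ and $t\in\Omega_N$, with $N_0$ independent of $D$.

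The norm of $\psi$ is at most $e^{D/4}$. So $|\mathcal L_{N_0}|\le Ce^{D/4}$ in $\Omega_{N_0}$, and this term contributes an analytic function to (7). Moreover $|\mathcal L_{N+1}-\mathcal L_N|\le C\eta^Ne^{D/4}$ in $\Omega_{N+1}$. After integration in $D$, the sum of these differences obeys (17). Since $\eta$ is arbitrary, $(|I_\pm^{(n)}|/(n!)^2)^{1/n}\to0$ whenever the drift is non-zero. *Thus, for every bounded distribution with a density,*

$$
\lim_{n\to\infty}\left(\frac{|F^{(n)}(\beta)|}{(n!)^2}\right)^{1/n}=0\qquad\text{for }\beta\ne\beta_c.\tag{18}
$$

The same holds for $I_-$ at $\beta_c$.

There remains $I_+$ at $\beta_0=\beta_c$. Let $\sigma^2$ be the variance of $\xi$ at $t=0$. The function $(Ee^{-\alpha\xi}-1)/\alpha$ has a simple zero near the origin,

$$
\alpha(t)=\alpha_1t+\alpha_2t^2+O(t^3),\qquad \alpha_1=\frac2{\sigma^2}\left.\frac{dE\xi}{dt}\right|_{t=0}\ne0.\tag{19}
$$

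Since $\xi$ has a density, the Riemann–Lebesgue lemma gives a $\delta\in(0,1/4)$ such that, at $t=0$, the only zero of $1-Ee^{\zeta\xi}$ in $|\mathrm{Re}\,\zeta|\le2\delta$ is the double zero at the origin. I now fix

$$
r=\frac{2\pi}{|\alpha_1|},\qquad|\log\eta|\ge32\Lambda r,\qquad N=\left\lfloor\frac D{4\Lambda r}\right\rfloor,\qquad\Delta=\{|t|<2r/D\}.\tag{20}
$$

Then $\Delta\subset\Omega_N$ and $\eta^N\le Ce^{-8D}$. The index $N$ will be dropped from $Q$ and $G$. Call a quantity *regular* if it is holomorphic in $\Delta$ and converges as $D\to\infty$, uniformly in $\Delta$, to a limit independent of $t$. The operators $Q^L$, $Q^R$ and $Q^0$ are regular.

Let $Y$ be the space of bounded holomorphic functions on $\Sigma$, and $X$ the space with weight $e^{\delta x_+}$. The versions of $Q$ are related by

$$
|(Q-Q^L)w(x)|\le Ce^{\delta(x_+-D)}\|w\|_Y,\tag{21}
$$

$$
|(Q^L-Q^0)w(x)|\le Ce^{-\mathrm{Re}\,x/2}\|w\|_X.\tag{22}
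$$

To check them, replace the factors of $B^mU$ one at a time. The function on which the replaced factor acts is holomorphic a distance $1/2$ beyond the points where it is evaluated. Its derivative therefore obeys the same bound as the function, up to a constant.

For (21), the two maps and their derivatives differ by $O(e^{\mathrm{Re}\,x-D})$, and $\varepsilon=O(e^{-D})$. One replacement thus costs $C\min(1,e^{x_+-D})=Ce^{d(x)-D}$. The outer factors, taken with two walls, preserve this weight, which is at most $e^{\delta(x_+-D)}$. For (22), one replacement costs $Ce^{(\delta-1)\mathrm{Re}\,x}$ when $\mathrm{Re}\,x\ge0$ and $C$ otherwise. Both are at most $Ce^{-\mathrm{Re}\,x/2}$, a weight preserved by free outer factors. In each case the sum over $m$ converges like $\sum(m+1)\eta^m$.

Far from a single wall, solutions have a simple form. Write $e_\alpha(x)=(1-e^{-\alpha x})/\alpha$, with $e_0(x)=x$. I claim that if $u\in X$ and $(1-Q^L)u=O(e^{-x_+/2})$ on the real line, then

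$$
u(x)=c_0+c_1e_\alpha(x)+O(e^{-\delta x}),\qquad x>0.\tag{23}
$$

Here and below $\alpha$ stands for a holomorphic function which differs from (19) by $O(\eta^N)$.

For the proof, note that the free operators multiply $e^{\zeta x}$ by $\hat U=Ee^{\zeta\xi}$, $\hat B=\hat U(1-e^{\lambda^2\zeta^2/2})$ and $\hat Q$, where

$$
(1-\hat B)(1-\hat Q)=1-\hat U+\hat B^N(\hat U-\hat B).
$$

In $|\mathrm{Re}\,\zeta|\le2\delta$, the function $1-\hat Q$ converges uniformly to the value of $(1-\hat U)/(1-\hat B)$ at $t=0$. By Rouché's theorem it has exactly two zeros there. Since $\hat B(0)=0$ and $|\hat B|\le\eta$ for $|\zeta|\le1$, they are $0$ and $-\alpha$, with $\alpha$ as stated. Also $|\hat Q|\le C\exp\{|\mathrm{Im}\,\zeta|/2-\lambda^2|\mathrm{Im}\,\zeta|^2/2\}$.

Let $u_>$ equal $u$ for $x>0$ and zero otherwise. The hypothesis, (22) and the bounds for $Q^0$ with weights $e^{\pm x/2}$ show that $f=(1-Q^0)u_>$ is $O(e^{-|x|/2})$. With $\tilde f(\zeta)=\int e^{-\zeta x}f(x)dx$, Laplace inversion gives

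$$
u_>(x)=f(x)+\frac1{2\pi i}\int_{\mathrm{Re}\,\zeta=2\delta}e^{\zeta x}\frac{\hat Q\tilde f}{1-\hat Q}\,d\zeta .
$$

Moving the line to $\mathrm{Re}\,\zeta=-2\delta$ yields (23). Explicitly, if the integrand is $e^{\zeta x}M(\zeta)/[\zeta(\zeta+\alpha)]$, then $c_1=M(-\alpha)$ and $c_0=[M(0)-M(-\alpha)]/\alpha$. If $u$ is regular and the hypothesis holds uniformly, these coefficients are regular, by dominated convergence, and the error is uniform. The argument covers also the limit operator, for which $\alpha=0$.

The next fact needed is that this limit operator $1-Q^L_\infty(0)$ maps $X$ onto $X$ and has a one dimensional kernel. To prove it I work at $t=0$ on the real line.

One has $(1-U^L)1=1/(1+e^x)$. Since $Ee^{-\xi/2}>1$, one also has $(U^L-1)e^{-x_+/2}\ge ce^{-x/2}$ for large $x$. For a large constant $C_1$, the bounded positive function $V=C_1-e^{-x_+/2}$ therefore satisfies $(1-U^L)V\ge ce^{-x_+/2}$ everywhere. It follows that

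$$
\sum_{m\ge0}(U^L)^me^{-x_+/2}\le C.\tag{24}
$$

So every source which is $O(e^{-x_+/2})$ has a bounded preimage under $1-U^L$.

This preimage is unique. Along a trajectory with one wall, the product of the first $m$ derivatives equals $\exp(x_0+\xi_1+\dots+\xi_m-x_m)$. It decreases with $m$, the $x_m$ are bounded below, and a centred walk has lower limit $-\infty$. Hence $(U^L)^m1\to0$ pointwise.

Now take $f\in X$. The function $u=f+v$ solves $(1-Q^L_\infty)u=f$ as soon as $(1-U^L)v=f_1$, where $f_1=U^LSf$. Both $f_1$ and its derivative are $O(e^{\delta x_+})$. Let $\chi$ be smooth, equal to $0$ for $x<0$ and to $1$ for $x>1$. The function $1-\hat U$ has no zero on $\mathrm{Re}\,\zeta=\delta$. By Wiener's lemma, the inverse of $1-U^0$ for the weight $e^{\delta x}$ is then the identity plus a bounded convolution.

Thus $v_0=(1-U^0)^{-1}(\chi f_1)$ and its derivative are $O(e^{\delta x})$. The remaining source,

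$$
f_1-(1-U^L)v_0=(1-\chi)f_1+(U^L-U^0)v_0,
$$

is $O(e^{-x_+/2})$ and is removed by (24). The identity $u=f+Q^L_\infty u$ extends $u$ to an element of $X$, which proves surjectivity.

The same correction applied to $x\chi(x)$ produces an element $h=x_++O(1)$ of the kernel. By (23), any other element differs from a multiple of $h$ by a bounded function, which must vanish. The kernel is therefore spanned by $h$.

Choose a bounded functional $\mu$ with $\mu(h)=1$. The map $u\mapsto((1-Q^L)u,\mu(u))$ is an isomorphism of $X$ onto $X\times\mathbb C$ in the limit. For large $D$ it remains one, with a regular inverse. So the kernel of $1-Q^L$ is spanned by a regular $h_L$, and every $u\in X$ lies within $C\|(1-Q^L)u\|_X$ of a multiple of $h_L$. The same holds at the right wall.

In the coordinate $y$, the source $\psi$ becomes $\psi_R=1/(1+e^y)$, and $G^R\psi_R$ is regular and $O(e^{-y_+/2})$. Let $w_R$ be a regular solution of $(1-Q^R)w_R=G^R\psi_R$. Using (23), normalize $h_L$ and $h_R$ and subtract a multiple of $h_R$ from $w_R$, so that for $x,y>0$

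$$
\begin{aligned}
h_L(x)&=e_\alpha(x+\kappa_L)+O(e^{-\delta x}),\\
h_R(y)&=e_{-\alpha}(y+\kappa_R)+O(e^{-\delta y}),\\
w_R(y)&=w_0+O(e^{-\delta y}).
\end{aligned}\tag{25}
$$

The numbers $\kappa_L,\kappa_R,w_0$ are regular. Put $\kappa=\kappa_L+\kappa_R$ and call $\kappa_0$ its limit, which is real.

The two walls can now be joined. Suppose that $u\in Y$ solves $(1-Q)u=\vartheta G\psi+f$, with $\vartheta\in\{0,1\}$ and $f\in Y$, and put

$$
\mathcal E=e^{-\delta D}(\|u\|_Y+\vartheta)+\|f\|_Y .
$$

Since $|G\psi|\le Ce^{d-D}$, the bound (21) gives $\|(1-Q^L)u\|_X\le C\mathcal E$. The reflection $y=D-x$ only changes the sign of $z$. So (21) holds at the right wall too, and its proof shows that the reflected $G\psi$ differs from $G^R\psi_R$ by $O(e^{-\delta D})$ in $X$. Therefore

$$
\begin{aligned}
u(x)&=c_Lh_L(x)+O(\mathcal Ee^{\delta x_+}),\\
u(D-y)&=\vartheta w_R(y)+c_Rh_R(y)+O(\mathcal Ee^{\delta y_+}),
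\end{aligned}\tag{26}
$$

with $|c_L|+|c_R|\le C(\|u\|_Y+\vartheta+\mathcal E)$. Comparing the two expressions at $x=D/2$ and at $x=D/2+1$, one finds at both points

$$
c_Le_\alpha(x+\kappa_L)+c_Re_\alpha(x-D-\kappa_R)-\vartheta w_0=O(\mathcal Ee^{\delta D/2}).\tag{27}
$$

The left side is a combination of $1$ and $e_\alpha(x-D/2)$, whose two coefficients thus obey the same bound. Since $|\alpha|D\le C$, it can be evaluated at $x=D+\kappa_R$ and at $x=-\kappa_L$ at the cost of a factor $CD$. With $W=e_\alpha(D+\kappa)$ this gives

$$
c_LW=\vartheta w_0+O(D\mathcal Ee^{\delta D/2}),\qquad -c_Re^{\alpha(D+\kappa)}W=\vartheta w_0+O(D\mathcal Ee^{\delta D/2}).\tag{28}
$$

In the variable $\omega=\alpha_1tD$, the ratio $W/D$ converges to $(1-e^{-\omega})/\omega$ uniformly in $\Delta$. The first zeros of the limit are $\pm2\pi i$. Hence $|W|\ge cD$ in the disc

$$
\Delta'=\{|t|<(1-\delta/2)r/D\}.
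$$

For $t\in\Delta'$, insert (28) in (26), using the first line for real $x\le D/2$ and the second for real $x\ge D/2$. The equation for $u$ extends the resulting bound from $\mathbb R$ to $\Sigma$, and one gets $\|u\|_Y\le C(\vartheta+D\mathcal Ee^{\delta D/2})$. On the right $\|u\|_Y$ has the small coefficient $CDe^{-\delta D/2}$, so that

$$
\|u\|_Y\le C(\vartheta+e^D\|f\|_Y).
$$

In particular $1-Q$ is injective on $Y$. The operator $Q$ is compact by Montel's theorem, because $|Qw|\le C|g'|\,\|w\|_Y$ on a wider strip and $g'$ vanishes at both ends of it. So $1-Q$ is invertible, with an inverse of norm at most $Ce^D$. Taking $\vartheta=1$ and $f=0$ in (26) and (28), and using $\varphi(0)\le e^{-D}$, one arrives at

$$
\mathcal L_N=\frac AW+O(e^{-\delta D/2})=\frac{A\,\alpha}{1-e^{-\alpha(D+\kappa)}}+O(e^{-\delta D/2}),\qquad t\in\Delta',\tag{29}
$$

where $A=w_0\,\ell h_L$ is regular.

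For $N'\ge N$ and $t\in\Delta'\cap\Omega_{N'}$ one has $\|Q_{N'}-Q_N\|\le Ce^{-8D}$. The bound $Ce^D$ on the inverse therefore persists, and in $\Delta'\cap\Omega_{N'+1}$

$$
|\mathcal L_{N'+1}-\mathcal L_{N'}|\le Ce^{2D}\eta^{N'}\le C\eta^{N'/2}.\tag{30}
$$

The limit $A_0$ of $A$ is fixed by symmetry. For small real $\omega$, (29) and (30) give $D\mathcal L\to A_0\omega/(1-e^{-\omega})$. For the walk with increments $-z$ they give $D\mathcal L'\to A_0'\omega/(e^\omega-1)$. Averaging (5) in the stationary state shows that $\mathcal L-\mathcal L'=Ez$, while $D\,Ez\to\sigma^2\omega/2$. Hence $A_0=A_0'=\sigma^2/2$. At $t=0$ one recovers the behaviour $\mathcal L\simeq\sigma^2/[2(D+\kappa_0)]$ known from [6,7,8].

The Taylor coefficients of $I_+$ can now be read off. Split $\nu\mathcal L$ into $\nu(\mathcal L-\mathcal L_N)$, $\nu(\mathcal L_N-A/W)$ and $\nu A/W$. The last part will contribute to the $n$th coefficient on the scale $(n-1)!\,(2/r)^n$, and the other two are exponentially smaller.

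For the first part, (20) shows that the domain of (30) contains the disc of radius $1/(8\Lambda(N'+1))$. By (17) and the choice of $\eta$, its contribution is at most $Cn!\,r^{-n}$. For the second part, Cauchy's inequality in $\Delta'$ gives at most

$$
C\int_0^\infty e^{-(1+\delta)D/2}\left(\frac D{(1-\delta/2)r}\right)^ndD\le Cn!\left(\frac{2/r}{(1+\delta)(1-\delta/2)}\right)^n,
$$

and $(1+\delta)(1-\delta/2)>1$.

The third part is meromorphic in the larger disc $\Delta$. By Rouché's theorem it has exactly two poles $t_\pm$ inside the circle $|t|=3r/(2D)$, given by $\alpha(D+\kappa)=\pm2\pi i$, and it is bounded on that circle. The function $\omega/(1-e^{-\omega})$ has residue $\pm2\pi i$ at $\pm2\pi i$. So the residues in $t$ are $\sigma^2t_\pm(1+o(1))/(4D\sinh2b)$, with $b$ taken at $\beta_c$. The $n$th coefficient of $\nu A/W$ is therefore

$$
-\frac{\sigma^2}{4D\sinh2b}\sum_\pm(1+o(1))\,t_\pm^{-n}+O\!\left(\left(\frac{2D}{3r}\right)^n\right).\tag{31}
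$$

The last term integrates to $O(n!\,(4/3r)^n)$, again negligible. From (19),

$$
t_\pm^{-1}=\frac{\alpha_1}{\pm2\pi i}\left(D+\kappa_0\pm\frac{2\pi i\alpha_2}{\alpha_1^2}+o(1)\right).\tag{32}
$$

In (31) and (32) the $o(1)$ terms do not depend on $n$ and vanish as $D\to\infty$.

One is left with integrals of $e^{-D/2}D^{n-1}(1+p(D)/D)^n(1+o(1))$, where $p(D)$ is bounded and tends to $p_\pm=\kappa_0\pm2\pi i\alpha_2/\alpha_1^2$. The weight $e^{-D/2}D^{n-1}$ has mass $2^n(n-1)!$ and concentrates at $D/n=2$. The range $D\le n$ contributes at most $Cn(n+C)^ne^{-n/2}$, an exponentially small fraction of this mass since $\sqrt e<2$. For $D\ge n$ the remaining factors are bounded. Each integral is thus $2^n(n-1)!\,(e^{p_\pm/2}+o(1))$.

The term $I_-$ and the analytic part of (7) are negligible on this scale. *For every bounded distribution with a density and $EJ_i\neq0$, one obtains as $n\to\infty$*

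$$
\frac{F^{(n)}(\beta_c)}{n!}=-\frac{\sigma^2e^{\kappa_0/2}}{4\pi\sinh2b}\,(n-1)!\left(\frac{\alpha_1}\pi\right)^n\left[\cos\left(\frac{\pi n}2-\frac{\pi\alpha_2}{\alpha_1^2}\right)+o(1)\right].\tag{33}
$$

Of any two consecutive cosines, at least one has modulus $1/\sqrt2$ or more. *The Taylor series has zero radius of convergence, and the free energy is not analytic at $\beta_c$.*

The growth rate and the phase in (33) are elementary functions of the first three moments of $\xi$ and of their temperature derivatives. In the first model, for example,

$$
\alpha_1=\frac{|EJ_i|+J/\sinh(2\beta_cJ)}{2\beta_c^2\,\mathrm{Var}J_i}.
$$

All other details of the distribution enter only through the positive factor $e^{\kappa_0/2}$, defined by the half line problems (25).

In conclusion, any amount of independent layered disorder removes the Onsager divergence from every derivative of the free energy, with or without frustration. When the couplings have a density, an essential singularity survives at the point (4). By (18) and (33), this is the only temperature at which the derivatives grow as fast as $(n!)^2$ times a geometric factor.

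For the model of [1] with independent rows, in which $J_i=J-K$ with probability $p\in(0,1)$, the bound (13) excludes a transition of finite order at every finite $K\ne0$. Suppose the two values are smeared by a bounded centred density, however narrow, and $pK\ne J$. Then (33) gives a transition of infinite order at $\sinh(2\beta_cJ)\sinh(2\beta_c|J-pK|)=1$. Its temperature diverges as $K\to\infty$, which accounts for its absence from the solution with frozen rows.

Two questions are left open. The proof of (33) needs a density in order to make $B$ small, so for strictly two-valued couplings I have proved smoothness but not the failure of analyticity. And (18) limits the strength of the Griffiths singularities proposed in [2] away from $\beta_c$, without deciding whether they occur.
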